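\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\qand}{\quad\text{and}\quad}
\newcommand{\qforal}{\quad\text{for all}\quad}

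\begin{document}

\title[Uniqueness of the predual for Lipschitz spaces]{Duality, peak functions and uniqueness\\ of the predual for Lipschitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an arbitrary pointed metric space. We prove that the Lipschitz-free space over $M$ is the strongly unique isometric predual of $\Lip_0(M)$, which solves the unique predual problem for Lipschitz spaces. Along each curve fragment in $M$, we split $\Lip_0(M)$ into an ideal and a commutative von Neumann algebra, and we obtain a matching Lebesgue decomposition for the functionals in any predual. Peak functions then show that every predual contains two explicit families of functionals, which together generate the free space. The result extends to complex scalars and to functions with values in the dual of a space with the Radon--Nikod\'ym property.
\end{abstract}

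\subjclass[2020]{46B04, 46B10, 46E15}
\keywords{Lipschitz-free spaces, unique predual, Lebesgue decomposition, Henkin functionals, peak functions}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{S:intro}

The weak-$*$ topology of $L^\infty[0,1]$ is determined by its norm. Indeed, by a theorem of Grothendieck \cite{Gro}, every isometry of $L^\infty[0,1]$ onto a dual Banach space is weak-$*$ continuous. One says that $L^1[0,1]$ is a \emph{strongly unique} predual. The underlying reason is that a functional in any predual has to be countably additive. The same rigidity holds for von Neumann algebras \cite{Sakai} and for the bounded holomorphic functions on the disc \cite{Ando}, while it fails for $\ell^1$.

Differentiation identifies $L^\infty[0,1]$ with the space of Lipschitz functions on $[0,1]$ that vanish at the origin. When the interval is replaced by a pointed metric space $M$, the resulting space $\Lip_0(M)$ still has a natural predual, namely the Lipschitz-free space $\F(M)$ spanned by the point evaluations. The \emph{unique predual problem} asks whether it can have any other (see \cite{Weaver, WeaverBook}). Our purpose is to show that it cannot:
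\begin{quote}
\emph{for every pointed metric space $M$, the space $\F(M)$ is the strongly unique predual of $\Lip_0(M)$.}
\end{quote}

Some cases follow from general principles, for which we refer to \cite{Godefroy}. If $M$ is a subset of an $\bR$-tree, then $\F(M)$ is an $L^1$-space \cite{Godard}. If $M$ is complete and purely $1$-unrectifiable, then $\F(M)$ has the Radon--Nikod\'ym property \cite{AGPP}. Both conditions imply strong uniqueness. The closest earlier work is that of Weaver \cite{Weaver}. He proved uniqueness of the predual for the space $\Lip(M)$ of bounded Lipschitz functions, and stated it for $\Lip_0(M)$ when $M$ has finite diameter or is complete and convex. Our understanding is that a gap has since been found in the passage from $\Lip$ to $\Lip_0$. The general case was left open there, and we know of no earlier treatment of it. We use none of the results just mentioned.

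Our method has a parallel in the work of Clou\^atre and Davidson \cite{CD} on the algebra $\A_d$ generated by the polynomial multipliers of the Drury--Arveson space. Their key step is a Lebesgue decomposition
\[
 \A_d^* \simeq \M_{d*}\oplus_1 \fW_* ,
\]
where $\fW$ is a commutative von Neumann algebra. The first summand consists of the Henkin functionals, which are determined by the behaviour of a function away from the boundary. The second is carried by thin interpolation sets, on which the complicated multiplier norm can be traded for a supremum norm. Questions about $\A_d$ are then settled by duality, using peak functions and two families of extreme functionals, one for each summand. That a Lebesgue decomposition can force uniqueness of a predual was shown, for operator algebras, by Kennedy and Yang \cite{KY}.

The theorems of \cite{CD} do not apply to Lipschitz functions, but a similar decomposition holds. Our interpolation sets are the images $K$ of bi-Lipschitz maps defined on compact subsets of the line. For such a set we have
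\[
 \Lip_0(M)\simeq \J(K)\oplus \fW ,
\]
where $\J(K)$ is the ideal of functions vanishing on $K$ and $\fW$ is again a commutative von Neumann algebra. A functional in an unknown predual splits into an element of $\fW_*$ and a norm convergent series of terms that live away from $K$. The first part is handled by measure theory and the second by peak functions. Here is how the paper is organized.

Section \ref{S:prelim} collects the background material.

In Section \ref{S:henkin} we introduce Henkin functionals on $\Lip_0(M)$. An observation of Godefroy and Talagrand \cite{GT} shows that every predual consists of such functionals. We prove that on an ideal $\J(K)$, a Henkin functional has no part concentrated at $K$ (Proposition \ref{P:ideal}).

The Lebesgue decomposition along a curve fragment is established in Section \ref{S:fragment} (Theorem \ref{T:lebesgue}).

In Section \ref{S:peak} we combine it with peak functions to show that integrals of derivatives along fragments belong to every predual (Theorem \ref{T:fragments}). This is the central step.

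Section \ref{S:concave} deals with a second family of functionals, attached to pairs of points with nothing between them. These also belong to every predual (Proposition \ref{P:concave}), and the two families together generate $\F(M)$ (Theorem \ref{T:span}).

Section \ref{S:unique} contains the main result (Theorem \ref{T:main}) and its extension to vector-valued functions (Theorem \ref{T:vector}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{S:prelim}

Scalars are real until the end of Section \ref{S:unique}.

\subsection{Preduals}\label{SS:preduals}
By a \emph{predual} of a Banach space $X$ we mean a closed subspace $Y\subset X^*$ such that the natural map $X\to Y^*$ is a surjective isometry. If $W$ is a Banach space and $U:X\to W^*$ is a surjective linear isometry, then $U^*(W)$ is a predual in this sense. Strong uniqueness means that $X$ has exactly one predual.

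Let $Y$ be a predual of $X$. We refer to $\sigma(X,Y)$ as the \emph{$Y$-topology}. Closed balls are compact in this topology, and so the norm is lower semicontinuous. We will use the following standard facts.
\begin{enumerate}[label=\normalfont{(P\arabic*)}]
\item A subspace $\N\subset X$ is $Y$-closed provided that every $Y$-limit of a net in its closed unit ball lies in $\N$ (Krein--Smulyan). A functional belongs to $Y$ if and only if its kernel is $Y$-closed.
\item If $\N$ is a $Y$-closed subspace, then $Y\cap \N^\perp$ is a predual of $X/\N$.
\item If one predual of $X$ is contained in another, then the two are equal (Hahn--Banach).
\end{enumerate}

A sequence $\{f_n\}_n\subset X$ will be called \emph{summable} if
\[
 \sup\Big\{ \Big\|\sum_{n=1}^N c_nf_n\Big\| : N\ge1,\ |c_n|\le 1\Big\}<\infty .
\]
In other words, the series $\sum_n f_n$ is weakly unconditionally Cauchy. In that case $\sum_n|\Phi(f_n)|<\infty$ for every $\Phi\in X^*$, so the series converges in the $Y$-topology for each predual $Y$.

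\subsection{Lipschitz spaces}\label{SS:lip}
Let $(M,d)$ be a metric space with a base point $o$. We write $B(x,r)$ for the open ball with centre $x$ and radius $r$. The space $\Lip_0(M)$ consists of the Lipschitz functions $f:M\to\bR$ with $f(o)=0$, with the norm
\[
 \|f\|=\sup_{x\ne y}\frac{|f(x)-f(y)|}{d(x,y)} .
\]
Let $\delta_x$ be the functional of evaluation at $x$. The closed linear span $\F(M)$ of these functionals is a predual of $\Lip_0(M)$, and on bounded sets the $\F(M)$-topology is that of pointwise convergence \cite{WeaverBook}.

Passing to the completion of $M$ changes neither $\Lip_0(M)$ nor $\F(M)$. \emph{We therefore assume that $M$ is complete.} A Lipschitz function $f$ that does not vanish at $o$ will be identified with $f-f(o)$. The same identification allows us to move the base point at will: it is isometric, and it preserves the functionals $\delta_x-\delta_y$.

\subsection{Functions on subsets of the line}\label{SS:line}
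Let $D\subset\bR$ be compact and non-empty, and let $I=[\min D,\max D]$. The components of $I\setminus D$ are the \emph{gaps} of $D$. A Lipschitz function on $D$ has a unique continuous extension to $I$ that is affine on each gap. We call it the \emph{affine extension}. It has the same Lipschitz constant as the original function.

Since $D$ has only countably many isolated points, a Lipschitz function $F$ on $I$ satisfies
\begin{equation}\label{e-flat}
 F|_D \text{ is locally constant}\quad\Longrightarrow\quad F'=0 \text{ a.e. on } D.
\end{equation}
In particular, two Lipschitz functions that agree on $D$ have the same derivative almost everywhere on $D$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Henkin functionals}\label{S:henkin}

The Henkin functionals of \cite{CD} are those that tend to zero along bounded sequences converging pointwise to zero. We cannot verify such a condition directly for the elements of an unknown predual. We therefore impose it only along the tails of summable series.

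\begin{defn}
A functional $\Phi\in\Lip_0(M)^*$ is \emph{Henkin} if
\[
 \Phi\Big(\sum_{n=1}^\infty f_n\Big)=\sum_{n=1}^\infty\Phi(f_n)
\]
for every summable sequence $\{f_n\}_n\subset\Lip_0(M)$, where the sum on the left is taken pointwise.
\end{defn}

The next lemma is due to Godefroy and Talagrand \cite{GT}. We include a proof since it is short.

\begin{lemma}[Godefroy--Talagrand]\label{L:GT}
Let $Y_1$ and $Y_2$ be preduals of a Banach space $X$, and let $\{f_n\}_n\subset X$ be summable. Then $\sum_nf_n$ has the same sum in the $Y_1$-topology as in the $Y_2$-topology. In particular, every element of every predual of $\Lip_0(M)$ is Henkin.
\end{lemma}

\begin{proof}
Let $s_j$ be the sum in the $Y_j$-topology and put $r=s_2-s_1$. Let $S$ be the set of all sums $\sum_{n\in A}f_n$, where $A$ is a finite set of indices. This set is bounded and contains $0$. For $h\in X$, define
\[
 \beta(h)=\sup_{x\in S}\|h+x\| .
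\]
Fix $x\in S$, and let $N$ exceed all of the indices that occur in $x$. The element $x+s_2-\sum_{n\le N}f_n$ is a $Y_2$-limit of elements of $S$. Hence
\[
 \Big\|h+x+s_2-\sum_{n\le N}f_n\Big\|\le\beta(h).
\]
Letting $N\to\infty$ in the $Y_1$-topology gives $\|h+x+r\|\le\beta(h)$. Thus $\beta(h+r)\le\beta(h)$ for every $h\in X$. It follows that
\[
 m\|r\|\le\beta(mr)\le\beta(0)\qforal m\ge1,
\]
so $r=0$. For the last statement, take $Y_1=\F(M)$.
\end{proof}

If all Henkin functionals belonged to $\F(M)$, our problem would now be solved. This condition is property (X) of \cite{GT}, and it implies weak sequential completeness (see \cite{Godefroy}). It therefore fails for $\F(c_0)$, which contains a copy of $c_0$ \cite{GK}. We will instead use the Henkin condition to decompose functionals.

Let $K\subset M$ be a closed set containing the base point, and put
\[
 \J(K)=\{g\in\Lip_0(M): g|_K=0\} \qand \rho(x)=\dist(x,K).
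\]
For $k\ge1$, let
\[
 \theta_k=\min\{1,\max\{0,2^k\rho-1\}\}.
\]
Set $\chi_1=\theta_1$, and $\chi_k=\theta_k-\theta_{k-1}$ for $k\ge2$. Each $\chi_k$ is a piecewise linear function of $\rho$, and the following properties are immediate.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item $\chi_k$ takes values in $[0,1]$ and is $2^k$-Lipschitz.
\item $\chi_k$ vanishes on $\{\rho\le2^{-k}\}$ and is constant on $\{\rho\ge2^{2-k}\}$.
\item At most two of the $\chi_k$ are non-zero at any point, and $\sum_k\chi_k=1$ on $M\setminus K$.
\end{enumerate}
For $g\in\J(K)$ we write $T_kg=\chi_kg$. Dyadic cut-offs of this kind around a point were used by Kalton \cite{Kalton}, and by Aliaga and Perneck\'a \cite{AP} to decompose functionals on $\Lip_0(M)$.

\begin{lemma}\label{L:cutoff}
If $g_1,\dots,g_N$ lie in the closed unit ball of $\J(K)$, then
\[
 \Big\|\sum_{k=1}^NT_kg_k\Big\|\le20 .
\]
\end{lemma}

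\begin{proof}
Fix $x,y\in M$ with $\rho(x)\le\rho(y)$. We have
\[
 (T_kg_k)(x)-(T_kg_k)(y)=(\chi_k(x)-\chi_k(y))g_k(x)+\chi_k(y)(g_k(x)-g_k(y)).
\]
By (b), the first term vanishes unless $\rho(x)<2^{2-k}$. In that case $|g_k(x)|\le2^{2-k}$, because $g_k$ vanishes on $K$. By (a), the two terms are therefore bounded by $4d(x,y)$ and $d(x,y)$ respectively. By (c), at most four indices $k$ contribute to the sum.
\end{proof}

We can now describe the action of a Henkin functional on the ideal $\J(K)$.

\begin{proposition}\label{P:ideal}
Every $\Phi\in\Lip_0(M)^*$ satisfies
\[
 \sum_{k=1}^\infty\|\Phi\circ T_k\|_{\J(K)^*}\le20\|\Phi\| .
\]
If $\Phi$ is Henkin, then $\Phi|_{\J(K)}=\sum_k\Phi\circ T_k$.
\end{proposition}

\begin{proof}
If $g_1,\dots,g_N$ lie in the closed unit ball of $\J(K)$, then
\[
 \sum_{k=1}^N\Phi(T_kg_k)\le20\|\Phi\|
\]
by Lemma \ref{L:cutoff}. Taking the supremum over each $g_k$ separately proves the inequality. Next, let $g\in\J(K)$. The sequence $\{T_kg\}_k$ is summable by Lemma \ref{L:cutoff}, and its pointwise sum is $g$ by (c). If $\Phi$ is Henkin, we obtain $\Phi(g)=\sum_k\Phi(T_kg)$.
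\end{proof}

The convergence of this series in the norm of $\J(K)^*$ is what will allow us to pass to limits along nets.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The dual space along a curve fragment}\label{S:fragment}

In this section we choose $K$ so that the quotient of $\Lip_0(M)$ by $\J(K)$ is isomorphic to a commutative von Neumann algebra.

\begin{defn}
A \emph{fragment} in $M$ is a bi-Lipschitz embedding $\gamma:D\to M$, where $D\subset\bR$ is a compact set of positive Lebesgue measure.
\end{defn}

Fix a fragment $\gamma:D\to M$. Put $t_0=\min D$, $I=[t_0,\max D]$ and $K=\gamma(D)$. We take $\gamma(t_0)$ as the base point.

For $f\in\Lip_0(M)$, let $Rf\in L^\infty(I)$ be the derivative of the affine extension of $f\circ\gamma$. Then $R$ is a bounded linear map with kernel $\J(K)$. Its range lies in
\[
 \fW=\{u\in L^\infty(I): u \text{ is constant on each gap of } D\},
\]
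which is the real part of a commutative von Neumann algebra. If a bounded net $\{f_i\}_i$ converges pointwise to $f$, then $\int_s^tRf_i\to\int_s^tRf$ for all $s,t\in I$. Step functions are dense in $L^1(I)$, so $Rf_i\to Rf$ in the weak-$*$ topology of $L^\infty(I)$. In particular, for each $w\in L^1(D)$ the functional
\[
 \Lambda_{\gamma,w}(f)=\int_Dw(t)(Rf)(t)\,dt
\]
belongs to $\F(M)$. We call it a \emph{fragment functional}. It does not depend on the choice of base point.

To go in the other direction, use McShane's theorem and a truncation to extend $\gamma^{-1}:K\to D$ to a Lipschitz map $\psi:M\to I$. Define a bounded linear map $E:L^\infty(I)\to\Lip_0(M)$ by
\[
 (Eu)(x)=\int_{t_0}^{\psi(x)}u(t)\,dt .
\]
Since $(Eu)(\gamma(t))=\int_{t_0}^tu$ for $t\in D$, it follows from \eqref{e-flat} that
\begin{equation}\label{e-RE}
 REu=u\quad\text{a.e. on } D\qforal u\in L^\infty(I).
\end{equation}
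If $u\in\fW$, then $t\mapsto\int_{t_0}^tu$ is already affine on the gaps, and so $REu=u$ on all of $I$. Consequently
\[
 P=\mathrm{id}-ER
\]
is a bounded projection of $\Lip_0(M)$ onto $\J(K)$, and
\[
 \Lip_0(M)=\J(K)\oplus E(\fW)\simeq\J(K)\oplus\fW .
\]
Here is the corresponding Lebesgue decomposition.

\begin{theorem}\label{T:lebesgue}
Let $\Phi$ be a Henkin functional on $\Lip_0(M)$. Then $\Phi\circ E$ is weak-$*$ continuous on $L^\infty(I)$, and
\begin{equation}\label{e-lebesgue}
 \Phi(f)=\sum_{k=1}^\infty\Phi(T_kPf)+\Phi(ERf)\qforal f\in\Lip_0(M).
\end{equation}
Moreover, $\sum_k\|\Phi\circ T_kP\|\le20\|P\|\,\|\Phi\|$.
\end{theorem}

\begin{proof}
The formula and the estimate follow from Proposition \ref{P:ideal}, since $f=Pf+ERf$ and $Pf\in\J(K)$.

For a Borel set $A\subset I$, put $\mu(A)=\Phi(E1_A)$. If the sets $A_n$ are disjoint and have union $A$, then $\{E1_{A_n}\}_n$ is summable with pointwise sum $E1_A$. As $\Phi$ is Henkin, we see that $\mu$ is countably additive. It vanishes on Lebesgue null sets, so it has a density $v\in L^1(I)$. The identity $\Phi(Eu)=\int_Iuv$ holds for simple functions $u$, and these are norm dense in $L^\infty(I)$. Hence it holds for all $u\in L^\infty(I)$.
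\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Peak functions}\label{S:peak}

Throughout this section and the next, $Y$ is an arbitrary predual of $\Lip_0(M)$. We do not yet know that $Y$-limits have anything to do with values at points. We do know that they preserve inequalities of the form $\|h+g\|\le C$. Taking $h$ to be a peak function shows that they are local. Norm inequalities involving distance functions are also used by Weaver \cite{Weaver} to recognize weak-$*$ closed sets.

\begin{lemma}\label{L:local}
Let $x,y\in M$ be distinct and put $r=d(x,y)$. Let $g$ be the $Y$-limit of a bounded net $\{g_i\}_i$ of functions, each of which is constant on $B(x,2r)$. Then $g(x)=g(y)$.
\end{lemma}

\begin{proof}
After scaling, we may assume that $\|g_i\|\le1/2$ for all $i$. Let
\[
 h=\max\{0,\,r-d(\cdot,x)\}.
\]
Then $\|h\|\le1$ and $h(x)-h(y)=r$. We claim that $\|h\pm g_i\|\le1$.

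Let $p,q\in M$. If both points lie in $B(x,2r)$, then $g_i(p)=g_i(q)$ and there is nothing to prove. Suppose then that $q\notin B(x,2r)$, so that $h(q)=0$. If $h(p)>0$, we have
\[
 d(p,q)\ge2r-d(p,x)\ge2h(p).
\]
In any event $|h(p)-h(q)|\le d(p,q)/2$, and the claim follows.

Passing to the limit gives $\|h\pm g\|\le1$. Therefore $|r\pm(g(x)-g(y))|\le r$ for both signs, which forces $g(x)=g(y)$.
\end{proof}

We are ready for the central step of the argument.

\begin{theorem}\label{T:fragments}
Every fragment functional belongs to $Y$.
\end{theorem}

\begin{proof}
Let $\gamma:D\to M$ be a fragment and let $w\in L^1(D)$. We use the notation of Section \ref{S:fragment}. Let $\{f_i\}_i$ be a net in the closed unit ball of $\Lip_0(M)$ with $\Lambda_{\gamma,w}(f_i)=0$, and suppose that it converges to $f$ in the $Y$-topology. By (P1), it is enough to prove that $\Lambda_{\gamma,w}(f)=0$.

By Tychonoff's theorem, we may pass to a subnet along which
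\begin{align*}
 Rf_i&\to u &&\text{in the weak-$*$ topology of } L^\infty(I),\\
 T_kPf_i&\to h_k &&\text{in the $Y$-topology, for every } k\ge1 .
\end{align*}
Lemma \ref{L:cutoff} and lower semicontinuity of the norm give
\[
 \Big\|\sum_{k=1}^Nc_kh_k\Big\|\le20\|P\|\quad\text{whenever } |c_k|\le1 .
\]
Thus $\{h_k\}_k$ is summable.

Let $\Phi\in Y$. This functional is Henkin by Lemma \ref{L:GT}, so we may apply \eqref{e-lebesgue} to each $f_i$. The $k$th term of the series is bounded by $\|\Phi\circ T_kP\|$ independently of $i$, and these bounds have a finite sum. Also, $\Phi\circ E$ is weak-$*$ continuous. We may therefore take the limit in $i$ term by term, and we find
\[
 \Phi(f)=\sum_{k=1}^\infty\Phi(h_k)+\Phi(Eu)\qforal\Phi\in Y .
\]
That is, $\sum_kh_k$ converges to $f-Eu$ in the $Y$-topology. By Lemma \ref{L:GT}, it converges to the same function pointwise. The partial sums are bounded, and hence
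\begin{equation}\label{e-sum}
 Rf-REu=\sum_{k=1}^\infty Rh_k
\end{equation}
in the weak-$*$ topology of $L^\infty(I)$.

Now fix $k$. All of the functions $T_kPf_i$ vanish on $\{\rho\le2^{-k}\}$. This set contains $B(x,2d(x,y))$ whenever $x,y\in K$ and $d(x,y)\le2^{-k-1}$. Lemma \ref{L:local} shows that $h_k(x)=h_k(y)$ for all such $x$ and $y$. Thus $h_k\circ\gamma$ is locally constant on $D$, and $Rh_k=0$ almost everywhere on $D$ by \eqref{e-flat}.

Combining this with \eqref{e-sum} and \eqref{e-RE}, we conclude that $Rf=u$ almost everywhere on $D$. Therefore
\[
 \Lambda_{\gamma,w}(f)=\int_Dwu=\lim_i\int_Dw\,Rf_i=0 . \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concave pairs and generators of the free space}\label{S:concave}

A metric space may contain no fragments at all, so a second family of functionals is needed.

\begin{defn}
A pair $(a,b)$ of distinct points of $M$ is \emph{concave} if for every $\ep>0$ there is $\eta>0$ such that
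\[
 d(a,x)+d(x,b)\ge d(a,b)+\eta\qforal x\notin B(a,\ep)\cup B(b,\ep).
\]
\end{defn}

By results of Aliaga and Guirao \cite{AG} and of Garc\'ia-Lirola, Petitjean, Proch\'azka and Rueda Zoca \cite{GPPR}, these are precisely the pairs for which $(\delta_a-\delta_b)/d(a,b)$ is a denting point of the unit ball of $\F(M)$. The next proposition can be deduced from that fact. We give a direct proof with an approximate peak function.

\begin{proposition}\label{P:concave}
If $(a,b)$ is a concave pair, then $\delta_a-\delta_b\in Y$.
\end{proposition}

\begin{proof}
Put $\ell=d(a,b)$ and fix $0<\ep<\ell/4$. Let $U=B(a,\ep)$ and $V=B(b,\ep)$. Choose $\eta$ as in the definition, and set $c=\eta/(\ell+\eta)$. The functions
\[
 u=(1-c)\,d(a,\cdot)\qand v=\ell-(1-c)\,d(\cdot,b)
\]
are $(1-c)$-Lipschitz. Since $(1-c)(\ell+\eta)=\ell$, we have $v\le u$ outside of $U\cup V$. Define
\[
 h=\max\{u,v\}\ \text{ on } V\qand h=u\ \text{ on } M\setminus V .
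\]
Then $h(a)=0$ and $h(b)=\ell$. Note that $h=\max\{u,v\}$ on all of $M\setminus U$. Hence $h$ is $(1-c)$-Lipschitz on each of the sets $M\setminus U$ and $M\setminus V$.

A pair of points contained in neither of these sets consists of some $x\in U$ and some $y\in V$. For such points $d(x,y)\ge\ell/2$, and
\[
 v(y)-u(x)=\ell-(1-c)\big(d(a,x)+d(y,b)\big)\le d(x,y)+2c\ep
\]
by the triangle inequality. Since also $|u(y)-u(x)|\le d(x,y)$, we obtain
\[
 |h(y)-h(x)|\le d(x,y)+2c\ep .
\]

Now let $g\in\Lip_0(M)$ satisfy $\|g\|\le1$ and $g(a)=g(b)$. The function $h\pm cg$ is $1$-Lipschitz on each of $M\setminus U$ and $M\setminus V$. For $x\in U$ and $y\in V$, we have $|g(y)-g(x)|\le2\ep$. Altogether,
\[
 \|h\pm cg\|\le1+8c\ep/\ell .
\]
The same inequality holds when $g$ is replaced by a $Y$-limit $f$ of such functions. Evaluating at $a$ and $b$ gives
\[
 \ell\pm c\,(f(b)-f(a))\le\ell+8c\ep ,
\]
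so that $|f(b)-f(a)|\le8\ep$. As $\ep$ was arbitrary, $f(a)=f(b)$. The conclusion follows from (P1).
\end{proof}

Next, we show that any two points can be joined by a Lipschitz path whose only jumps occur across concave pairs. Related subdivision arguments appear in \cite{AGPP} and \cite{Veeorg}. This is the one place where completeness of $M$ is used.

\begin{lemma}\label{L:chain}
Let $p,q\in M$ be distinct and put $L=d(p,q)$. There are a closed set $D\subset[0,L]$ containing $0$ and $L$, and a $2$-Lipschitz map $\gamma:D\to M$ with $\gamma(0)=p$ and $\gamma(L)=q$, with the following property. For each gap $(s,t)$ of $D$, either $\gamma(s)=\gamma(t)$ or the pair $(\gamma(s),\gamma(t))$ is concave.
\end{lemma}

\begin{proof}
Let $\omega(t)=t+t/(1+t)$. Then $t\le\omega(t)\le2t$ for $t\ge0$, and
\begin{equation}\label{e-omega}
 \lambda\,\omega(t)<\omega(\lambda t)\quad\text{for } t>0 \text{ and } 0<\lambda<1 .
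\end{equation}
Call a pair $(D,\gamma)$ \emph{admissible} if $D$ is a closed subset of $[0,L]$ containing $0$ and $L$, if $\gamma:D\to M$ is $2$-Lipschitz with $\gamma(0)=p$ and $\gamma(L)=q$, and if
\begin{equation}\label{e-gap}
 d(\gamma(s),\gamma(t))\le\omega(t-s)\quad\text{for each gap } (s,t) \text{ of } D.
\end{equation}
There is an admissible pair with $D=\{0,L\}$. We order admissible pairs by extension.

Let $\{(D_\alpha,\gamma_\alpha)\}_\alpha$ be a non-empty totally ordered family, and let $D$ be the closure of $\bigcup_\alpha D_\alpha$. Since $M$ is complete, the maps $\gamma_\alpha$ have a common $2$-Lipschitz extension $\gamma:D\to M$. A gap $(s,t)$ of $D$ is contained in a gap $(s_\alpha,t_\alpha)$ of $D_\alpha$ for each $\alpha$. Both $s$ and $t$ lie in the closure of $\bigcup_\alpha D_\alpha$, and this union does not meet $(s,t)$. Hence $s_\alpha\to s$ and $t_\alpha\to t$, so \eqref{e-gap} passes to the limit. By Zorn's lemma, there is a maximal admissible pair $(D,\gamma)$.

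Suppose that $(s,t)$ is a gap of $D$ such that $a=\gamma(s)$ and $b=\gamma(t)$ are distinct and do not form a concave pair. Then there are $\ep>0$ and points $x_n\notin B(a,\ep)\cup B(b,\ep)$ with
\[
 d(a,x_n)+d(x_n,b)\to d(a,b).
\]
After passing to a subsequence, there is $0<\lambda<1$ such that
\[
 d(a,x_n)\to\lambda\,d(a,b)\qand d(x_n,b)\to(1-\lambda)\,d(a,b).
\]
Put $m=s+\lambda(t-s)$. By \eqref{e-gap} and \eqref{e-omega}, for $n$ large we have
\[
 d(a,x_n)\le\omega(m-s)\qand d(x_n,b)\le\omega(t-m).
\]
Extend $\gamma$ to $D\cup\{m\}$ by setting $\gamma(m)=x_n$. The two new gaps satisfy \eqref{e-gap}. The extension is $2$-Lipschitz, as one sees from $\omega(r)\le2r$ and the triangle inequality through $a$ or $b$. This contradicts maximality.
\end{proof}

\begin{theorem}\label{T:span}
The fragment functionals, together with the functionals $\delta_a-\delta_b$ for concave pairs $(a,b)$, span a norm dense subspace of $\F(M)$.
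\end{theorem}

\begin{proof}
Let $f\in\Lip_0(M)$ be annihilated by all of these functionals. By the Hahn--Banach theorem, it suffices to prove that $f$ is constant.

Let $p\ne q$, and take $\gamma:D\to M$ from Lemma \ref{L:chain}. Let $F$ be the affine extension of $f\circ\gamma$ to $[0,L]$. By the assumption on $f$, the function $F$ is constant on each gap of $D$. We claim that $F'=0$ almost everywhere on $D$.

For $n\ge1$, let $D_n$ be the set of those $t\in D$ such that
\[
 |F(s)-F(t)|\ge|s-t|/n\quad\text{for all } s\in[0,L] \text{ with } |s-t|<1/n .
\]
Each $D_n$ is closed, and their union contains every point of $D$ at which $F$ has a non-zero derivative. If the claim fails, then some $D_n$ has positive measure. It thus has a compact subset $D'$ of positive measure and of diameter less than $1/n$. For $s,t\in D'$ we have
\[
 |s-t|/n\le|F(s)-F(t)|\le\|f\|\,d(\gamma(s),\gamma(t)).
\]
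Hence the restriction $\sigma$ of $\gamma$ to $D'$ is a fragment. The affine extension of $f\circ\sigma$ agrees with $F$ on $D'$, so its derivative equals $F'$ almost everywhere on $D'$. Also, $|F'|\ge1/n$ almost everywhere on $D'$. Taking $w$ to be the sign of $F'$, we find
\[
 \Lambda_{\sigma,w}(f)=\int_{D'}|F'|>0,
\]
contrary to the assumption on $f$. This proves the claim.

Thus $F'=0$ almost everywhere on $[0,L]$, and $f(p)=F(0)=F(L)=f(q)$.
\end{proof}

\begin{example}
Neither family can be dispensed with. A Banach space has no concave pairs, because of midpoints. A countable metric space has no fragments. If $M\subset\bR$ is a Cantor set of positive measure, then the concave pairs are the endpoints of the gaps, and Theorem \ref{T:span} reflects the formula
\[
 f(q)-f(p)=\int_{M\cap[p,q]}f'(t)\,dt+\sum_{(a,b)}\big(f(b)-f(a)\big).
\]
Here $p<q$ are points of $M$, and the sum runs over the gaps contained in $[p,q]$.
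\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniqueness of the predual}\label{S:unique}

All that remains is to assemble the pieces.

\begin{theorem}\label{T:main}
Let $M$ be a pointed metric space. Then $\F(M)$ is the only predual of $\Lip_0(M)$.
\end{theorem}

\begin{proof}
We may assume that $M$ is complete. Let $Y$ be a predual. By Theorem \ref{T:fragments} and Proposition \ref{P:concave}, it contains both families of functionals from Theorem \ref{T:span}. Since $Y$ is norm closed, we have $\F(M)\subset Y$. Equality follows from (P3).
\end{proof}

\begin{corollary}\label{C:isometry}
Let $W$ be a Banach space. Every surjective linear isometry $U:\Lip_0(M)\to W^*$ is the adjoint of a surjective linear isometry from $W$ onto $\F(M)$. In particular, $\Lip_0(M)$ and $\Lip_0(N)$ are linearly isometric if and only if $\F(M)$ and $\F(N)$ are.
\end{corollary}

\begin{proof}
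The space $U^*(W)$ is a predual of $\Lip_0(M)$, so it equals $\F(M)$. The restriction of $U^*$ to $W$ is the required isometry.
\end{proof}

We finish with a vector-valued version. Let $Z$ be a Banach space, and let $\Lip_0(M,Z^*)$ be the space of Lipschitz maps from $M$ to $Z^*$ that vanish at the base point, normed by the Lipschitz constant. For $x\in M$ and $z\in Z$, put $(\delta_x\otimes z)(f)=\ip{f(x),z}$. The unit ball of $\Lip_0(M,Z^*)$ is compact for pointwise weak-$*$ convergence. By the Dixmier--Ng theorem, the closed span $\F(M,Z)$ of the functionals $\delta_x\otimes z$ is a predual.

Some condition on $Z$ is necessary for uniqueness, since $\Lip_0(M,Z^*)$ is isometric to $Z^*$ when $M$ has two points. Recall that a unit vector $z\in Z$ is \emph{strongly exposed} if there is $z^*\in Z^*$ with $\|z^*\|=z^*(z)=1$ such that the diameter of the slice
\[
 \{y\in Z:\|y\|\le1,\ z^*(y)>1-\alpha\}
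\]
tends to $0$ with $\alpha$. If $Z$ has the Radon--Nikod\'ym property, then its unit ball is the closed convex hull of its strongly exposed points \cite{Phelps}.

\begin{theorem}\label{T:vector}
Let $M$ be a pointed metric space. Let $Z$ be a real or complex Banach space which is the closed real span of the strongly exposed points of its unit ball. Then $\F(M,Z)$ is the only predual of $\Lip_0(M,Z^*)$.
\end{theorem}

\begin{proof}
First assume that $Z$ is real. Let $Y$ be a predual, and let $z$ be strongly exposed by $z^*$. Define
\[
 Q:\Lip_0(M,Z^*)\to\Lip_0(M),\qquad (Qg)(x)=\ip{g(x),z}.
\]
This map is contractive and has the isometric right inverse $h\mapsto hz^*$. Hence it identifies the quotient by $\N=\ker Q$ isometrically with $\Lip_0(M)$.

We claim that $\N$ is $Y$-closed. Given $\ep>0$, choose $\alpha>0$ so that the slice above has diameter at most $\ep$. Let $v\in Z^*$ satisfy $\|v\|\le1$ and $v(z)=0$. On the slice we have $z^*\pm\alpha v\le1+\alpha\ep$, and on the rest of the unit ball we have $z^*\pm\alpha v\le1$. Thus $\|z^*\pm\alpha v\|\le1+\alpha\ep$. By convexity,
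\[
 \|\lambda z^*\pm\alpha v\|\le1+\alpha\ep\quad\text{for } -1\le\lambda\le1 .
\]
Fix distinct points $x,y\in M$ and let $h=d(\cdot,x)-d(o,x)$. Applying the last inequality to difference quotients gives
\[
 \|hz^*\pm\alpha g\|\le1+\alpha\ep
\]
for every $g$ in the closed unit ball of $\N$. The same bound holds for a $Y$-limit $f$ of such functions. Evaluating at $x$ and $y$ and pairing with $z$, we obtain
\[
 |(Qf)(y)-(Qf)(x)|\le\ep\,d(x,y).
\]
Since $\ep$, $x$ and $y$ were arbitrary, $Qf=0$. The claim follows from (P1).

By (P2), the space $\{\Psi\in\Lip_0(M)^*:\Psi\circ Q\in Y\}$ is a predual of $\Lip_0(M)$. It equals $\F(M)$ by Theorem \ref{T:main}. Therefore $\delta_x\otimes z=\delta_x\circ Q$ lies in $Y$ for every $x\in M$. By the assumption on $Z$ we have $\F(M,Z)\subset Y$, and (P3) gives equality.

Now let $Z$ be complex, and let $Z_\bR$ be the underlying real space. Taking real parts identifies $Z^*$ isometrically with $(Z_\bR)^*$. If $Y$ is a complex predual of $\Lip_0(M,Z^*)$, then $\{\re\Phi:\Phi\in Y\}$ is a real predual of $\Lip_0(M,(Z_\bR)^*)$. By the first part, it equals $\F(M,Z_\bR)$ whatever the choice of $Y$. A complex functional is determined by its real part, so $Y$ is unique.
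\end{proof}

Taking $Z=\bC$ shows that Theorem \ref{T:main} also holds for complex scalars. Other admissible targets include all reflexive spaces, $\ell^\infty$, and the bounded operators on a separable Hilbert space. We do not know whether it is enough to assume that $Z$ is the strongly unique predual of $Z^*$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
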